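\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,esint,a4wide}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\dm}{\,d\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}

\title[Potential estimates for general kernels]{Potential estimates and the Wiener criterion for nonlocal equations with general kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
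\subjclass[2020]{35R11, 31C45, 35B65, 47G20, 35R06}
\keywords{Nonlinear nonlocal equation; singular kernel; general order; Wolff potential; Wiener criterion}

\begin{document}

\begin{abstract}
We study nonlocal equations of $p$-Laplace type, $1<p<\infty$, with measurable coefficients and a kernel comparable to a symmetric $p$-L\'evy measure. This measure may be singular, anisotropic and of general order; we assume only that its intrinsic distance is doubling. We prove that nonnegative entire solutions with measure data are, up to their infimum, pointwise comparable to an explicit nonlinear potential. We also give a necessary and sufficient test for the regularity of a boundary point. In particular, neither the size of solutions nor the set of regular points depends on the coefficients. For kernels with a regular density we recover the Wolff potential and the Wiener series. For singular kernels the classical Wiener test is false, and the correct potential and test count chains of long jumps.
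\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the pointwise behavior of solutions to nonlinear integro-differential equations
\begin{equation}\label{eq}
\cL u(x)\coloneqq \mathrm{P.V.}\int_{\R^n}|u(x)-u(x+h)|^{p-2}(u(x)-u(x+h))\,a(x,x+h)\,\nu(dh)=\mu\quad\text{in }\Omega .
\end{equation}
Here $1<p<\infty$, $\Omega\subset\R^n$ is open, and $\mu$ is a nonnegative Radon measure. The symmetric Borel measure $\nu$ on $\R^n\setminus\{0\}$ and the Borel function $a$ satisfy
\begin{equation}\label{ass}
\int\min\{1,|h|^p\}\,\nu(dh)<\infty,\qquad \Lambda^{-1}\le a(x,y)=a(y,x)\le\Lambda .
\end{equation}

The choice $\nu(dh)=|h|^{-n-sp}dh$, $a\equiv1$ gives the fractional $p$-Laplacian, whose De Giorgi theory is due to Di Castro, Kuusi and Palatucci \cite{DKP}. Ok and Song \cite{OS} proved local boundedness, H\"older continuity and Harnack inequalities for the kernels of general order
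\begin{equation}\label{general}
\nu(dh)=\phi(|h|)\,|h|^{-n-p}\,dh,
\end{equation}
including borderline orders close to $1$. A basic singular example is the orthotropic measure
\begin{equation}\label{axes}
\nu(A)=\sum_{i=1}^n\int_{\R}\one_A(t\mathbf{e}_i)\,\frac{dt}{|t|^{1+s_ip}},\qquad 0<s_i<1 .
\end{equation}

A central question in this area is how much of the theory of the $p$-Laplacian survives for general kernels. H\"older estimates are available for large classes of singular kernels; see \cite{DK,CKa} for $p=2$ and \cite{CKi,Che,Sch} for nonlinear equations. The finer part of the local theory rests on two theorems of Kilpel\"ainen and Mal\'y \cite{KM}. The first bounds a superharmonic function from above and below by the Wolff potential of its Riesz measure. The second, which completes the work of Maz'ya \cite{Maz}, characterizes regular boundary points by the Wiener test. For $p=2$ the independence of these objects from the coefficients goes back to Littman, Stampacchia and Weinberger \cite{LSW}. For kernels comparable to $|x-y|^{-n-sp}$, potential estimates were proved by Kuusi, Mingione and Sire \cite{KMS}, and the Wiener criterion by Kim, Lee and Lee \cite{KLL1}. See \cite{KLL2} for Orlicz growth and \cite{BBK,KLW} for recent developments.

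Singular kernels behave differently even when $p=2$ and $a\equiv1$. The Harnack inequality may fail, and the Green function may be infinite away from its pole \cite{BS,BC}. In the linear case one can turn to the heat kernel, which Kassmann, Kim and Kumagai \cite{KKK} estimated sharply for \eqref{axes} with equal orders and measurable coefficients. For $p\ne2$ there is no such tool. We know of no earlier two-sided potential estimate or boundary regularity test for nonlinear equations with singular kernels.

We prove versions of both theorems of Kilpel\"ainen and Mal\'y for every $p$ and every $\nu$ whose intrinsic distance is doubling. The main point is to find the right potential. Mass located far from $x$ is felt by $u$ at a small scale around $x$ if it can be reached from $x$ by a chain of long jumps. Since the equation is nonlinear, one might expect a nested sequence of Wolff potentials. It turns out that the chains can be summed \emph{linearly} at each scale, and the nonlinearity enters only in the sum over scales. For the lower bound, we show that the increments of the infima of $u$ over dyadic balls satisfy a linear convolution inequality. For the upper bound, we run the iteration of \cite{KM} at all points at once, with levels that are functions instead of constants.

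Several ingredients are borrowed. The test function in Lemma~\ref{lem.km} is that of \cite{KM}, and Lemma~\ref{lem.pos} follows \cite{DKP}. The truncation arguments come from \cite{BCLS,BG}, and the slowly varying sequences of Section~\ref{sec5} are frequency envelopes in the sense of \cite{Tao}. Intrinsic metrics for nonlocal forms are studied in \cite{FLW}. Series of convolution powers of the large jumps appear in estimates for L\'evy densities, for instance in \cite{Kno}.

\subsection{Assumptions and main results}
Throughout, $q\coloneqq p-1$. A \emph{gauge} is a continuous, even, subadditive function $d:\R^n\to[0,\infty)$ with $d(0)=0$. The \emph{intrinsic distance} of $\nu$ and its balls are
\[
\rho(h)\coloneqq\sup\Big\{d(h): d\text{ is a gauge},\ \int d^p\,d\nu\le1\Big\},\qquad B_r(x)\coloneqq\{y:\rho(y-x)<r\}.
\]
We write $V_r\coloneqq|B_r(0)|$ and $\overline B_r(x)\coloneqq\{y:\rho(y-x)\le r\}$. Our only assumption besides \eqref{ass} is that
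\begin{equation}\label{D}
0<V_{2r}\le D\,V_r<\infty\qquad\text{for all }r>0 .
\end{equation}
Section~\ref{sec7} verifies \eqref{D} for the kernels of \cite{OS}, for their versions with an arbitrary nondegenerate angular measure, and for \eqref{axes}.

For a small parameter $\varepsilon>0$ define
\begin{equation}\label{defK}
\beta_r\coloneqq\frac{\one_{B_r(0)}}{V_r},\qquad \nu_r\coloneqq r^p\,\nu|_{\{\rho\ge r\}},\qquad \pi_r\coloneqq\beta_{3r}\,dx+\nu_r,\qquad K_r\coloneqq\sum_{k=0}^\infty\varepsilon^k\,\pi_r^{*k}*\beta_r .
\end{equation}
Let $r_j\coloneqq2^{-j}$ for $j\in\Z$, and abbreviate $K_j\coloneqq K_{r_j}$, and likewise $\beta_j,\nu_j,\pi_j$. Our potentials are
\begin{equation}\label{defW}
\bW_{j_0}\mu(x)\coloneqq\sum_{j\ge j_0}\big(r_j^p\,K_j*\mu(x)\big)^{1/q},\qquad \bW\mu\coloneqq\lim_{j_0\to-\infty}\bW_{j_0}\mu .
\end{equation}
Keeping only the term $k=0$ in \eqref{defK} would give the usual Wolff potential for the distance $\rho$.

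Let $\mathbf m$ be the image of $dx\,\nu(dh)$ under $(x,h)\mapsto(x,x+h)$; it is a symmetric measure. With $\Delta f\coloneqq f(x)-f(y)$ and $\cJ(t)\coloneqq|t|^{p-2}t$, put
\[
\cE(f)\coloneqq\iint|\Delta f|^p\dm,\qquad \cE_r(f)\coloneqq\cE(f)+r^{-p}\|f\|_p^p,\qquad \langle\cL u,\varphi\rangle\coloneqq\frac12\iint\cJ(\Delta u)\,\Delta\varphi\;a\dm .
\]
Let $W\coloneqq\{f\in L^p(\R^n):\cE(f)<\infty\}$, with norm $\cE_1^{1/p}$, and let $W_0(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $W$. We denote by $W^b_\loc(\Omega)$ the set of $u\in L^\infty(\R^n)$ with $\zeta u\in W$ for all $\zeta\in C_c^\infty(\Omega)$. Such a function is a \emph{bounded supersolution} in $\Omega$ if the distribution $\cL u$ is nonnegative there. It is then a Radon measure, called the Riesz measure of $u$.

A measurable $u\ge0$ on $\R^n$, finite a.e., is a \emph{solution to \eqref{eq}} if, along some sequence $k\to\infty$, the truncations $u\wedge k$ are bounded supersolutions in $\Omega$ whose Riesz measures converge vaguely to $\mu$. This includes nonnegative bounded supersolutions and nonnegative weak solutions of finite energy (Lemma~\ref{lem.kato}), and it allows singular $\mu$. We use the representative
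\[
u_*(x)\coloneqq\lim_{r\to0}\operatorname*{ess\,inf}_{B_r(x)}u,
\]
which equals $u$ a.e.\ in $\Omega$ (Remark~\ref{rmk.leb}). We extend $\mu$ by zero outside $\Omega$.

In the following statements we assume \eqref{ass} and \eqref{D}. The parameter $\varepsilon$ is any number in $(0,\varepsilon_0]$, where $\varepsilon_0=\varepsilon_0(p,D,\Lambda)>0$, and $C=C(p,D,\Lambda,\varepsilon)$.

\begin{theorem}[Two-sided potential estimate]\label{thm.main}
Let $u\ge0$ be a solution to \eqref{eq} in $\R^n$. Then for all $x\in\R^n$ and $j_0\in\Z$,
\[
C^{-1}u_*(x)\le\inf_{B_{r_{j_0}}(x)}u+\bW_{j_0}\mu(x)\le C\,u_*(x).
\]
In particular, $C^{-1}\bW\mu\le u_*-\inf_{\R^n}u\le C\,\bW\mu$ everywhere.
\end{theorem}

\begin{corollary}[Comparison of different operators]
Let $\cL_1,\cL_2$ have the same $\nu$ and any coefficients satisfying \eqref{ass}. Let $u_i\ge0$ solve $\cL_iu_i=\mu_i$ in $\R^n$. If $\mu_1\le\mu_2$ and $\inf u_1=0$, then $(u_1)_*\le C(u_2)_*$.
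\end{corollary}

In a domain, the exterior values of $u$ act as an additional source in the upper bound. In the lower bound, the chains are stopped near the boundary.

\begin{theorem}[Local potential estimates]\label{thm.loc}
Let $u\ge0$ be a solution to \eqref{eq} in $\Omega$, and let $x\in\Omega$.
\begin{itemize}
\item[(i)] Let $j_0\in\Z$, $S_{j_0}\coloneqq\R^n$, and $S_j\coloneqq\{y:B_{r_j}(y)\not\subset\Omega\}$ for $j>j_0$. Then
\[
u_*(x)\le C\,\bW_{j_0}\mu(x)+C\sum_{j\ge j_0}\big(K_j*(u^q\one_{S_j})(x)\big)^{1/q}.
\]
\item[(ii)] There is $N_2=N_2(D)$ with the following property. If $\chi_j$ is the indicator of $\{y:B_{N_2r_j}(y)\subset\Omega\}$ and $P_jf\coloneqq\chi_j\,(\pi_j*f)$, then
\[
\sum_{j\in\Z}\Big(r_j^p\sum_{k\ge0}\varepsilon^kP_j^k\big[\chi_j\,(\beta_j*\mu)\big](x)\Big)^{1/q}\le C\,u_*(x).
\]
\end{itemize}
\end{theorem}

Now let $\Omega$ be bounded. For each bounded continuous $g\in W$ there is a unique $u_g\in g+W_0(\Omega)$ with $\cL u_g=0$ in $\Omega$. A point $x_0\in\partial\Omega$ is \emph{regular} if $\operatorname{ess\,lim}_{x\to x_0}u_g(x)=g(x_0)$ for every such $g$. For compact $F$ put
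\[
\capa_r(F)\coloneqq\inf\{\cE_r(f):f\in W,\ f\ge1\text{ a.e.\ near }F\},\qquad \vartheta_j(y)\coloneqq\frac{r_j^p}{V_{r_j}}\capa_{r_j}\big(\overline B_{r_j}(y)\setminus\Omega\big).
\]

\begin{theorem}[Wiener criterion]\label{thm.wiener}
A point $x_0\in\partial\Omega$ is regular if and only if
\begin{equation}\label{wiener}
\sum_{j=0}^\infty\big(K_j*\vartheta_j(x_0)\big)^{1/q}=\infty .
\end{equation}
In particular, regularity does not depend on the coefficient $a$.
\end{theorem}

\begin{remark}
For the kernels \eqref{general} of \cite{OS}, set $\Phi(t)\coloneqq\int_0^t\phi(\tau)\,d\tau/\tau$. Then
\begin{equation}\label{WOS}
\bW\mu(x)\asymp\int_0^\infty\Big(\frac{\mu(\{|y-x|<t\})}{t^{n-p}\,\Phi(t)}\Big)^{1/q}\frac{dt}{t},
\end{equation}
with constants that stay bounded as the order tends to $1$. Condition \eqref{wiener} reduces to the classical test $\sum_j\vartheta_j(x_0)^{1/q}=\infty$. For \eqref{axes} with $s_i\equiv s$ we find instead
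\begin{equation}\label{Waxes}
\bW\mu(x)\asymp\int_0^\infty\Big(t^{sp-n}\int\prod_{i=1}^n\Big(1+\frac{|x_i-y_i|}{t}\Big)^{-1-sp}\mu(dy)\Big)^{1/q}\frac{dt}{t}.
\end{equation}
If $n>2sp+1$, then $\bW\delta_0$ is infinite on the coordinate axes, and the classical Wiener test is false. These facts are proved in Section~\ref{sec7}. We do not claim that \eqref{D} is necessary, nor that the two bounds of Theorem~\ref{thm.loc} match when $\Omega\ne\R^n$.
\end{remark}

Section~\ref{sec2} collects the properties of $\rho$ and $K_r$, and Section~\ref{sec3} derives Sobolev and Poincar\'e inequalities from \eqref{D}. Section~\ref{sec4} contains the estimates at a single scale. We prove Theorems~\ref{thm.main} and~\ref{thm.loc} in Section~\ref{sec5}, and Theorem~\ref{thm.wiener} in Section~\ref{sec6}. Section~\ref{sec7} treats examples.

\section{Preliminaries}\label{sec2}

\subsection{Notation}
Constants $c,C>0$ depend only on $p,D,\Lambda$, and also on $\varepsilon$ when $K_r$ is involved. Infima of functions defined a.e.\ are essential infima. Balls written without a center are concentric.

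The space $W$ is reflexive, and mollifications converge in it. Hence $W_0(\Omega)$ contains every $f\in W$ with compact support in $\Omega$. It also contains every $L^p$-limit of a sequence of its elements that is bounded in $W$. For $u\in W^b_\loc(\Omega)$, H\"older's inequality shows that $\langle\cL u,\varphi\rangle$ is continuous on the functions $\varphi\in W$ supported in a fixed compact subset of $\Omega$. Such $\varphi$ can therefore be used as test functions.

\subsection{The intrinsic distance}

\begin{lemma}\label{lem.geo}
The function $\rho$ is a gauge that defines the Euclidean topology. Its balls are bounded, and $V_{3r}\ge2V_r$. Moreover, the following hold for every $r>0$.
\begin{itemize}
\item[(i)] There is a gauge $d_r$ with $\int d_r^p\,d\nu\le1$ and $d_r\ge c_0r$ on $\{\rho\ge r\}$, where $c_0=c_0(D)\in(0,1)$.
\item[(ii)] $\nu(\{\rho\ge r\})\le Cr^{-p}$ and $\int(1+\rho/r)^q\,d\pi_r\le C$.
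\item[(iii)] There is a continuous $\eta:\R^n\to[0,1]$, equal to $1$ on $B_r$ and to $0$ outside $B_{2r}$, such that $\int|\eta(x+h)-\eta(x)|^p\,\nu(dh)\le Cr^{-p}$ for all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\rho$ is even, subadditive and lower semicontinuous. By \eqref{ass} it is at least a positive multiple of $\min\{1,|h|\}$. By Steinhaus' theorem, $B_{2r}(0)\supset B_r(0)-B_r(0)$ is a neighborhood of $0$. So $\rho$ is continuous at $0$, hence finite and continuous everywhere, and it defines the Euclidean topology. If $B_r$ were unbounded, then $B_{2r}$ would contain infinitely many disjoint translates of a Euclidean ball, contrary to \eqref{D}. Thus $\rho$ takes the value $2r$, and $B_{3r}$ contains two disjoint balls of radius $r$.

(i) Let $k\ge0$ and $R=2^kr$. By \eqref{D}, the set $\{R\le\rho<2R\}$ is covered by $N=N(D)$ balls $B_{R/4}(z_{k,i})$ with centers in it. Choose gauges $d_{k,i}$ with $\int d_{k,i}^p\,d\nu\le1$ and $d_{k,i}(z_{k,i})\ge3R/4$. Since $d_{k,i}\le\rho$, we have $d_{k,i}\ge R/2$ on $B_{R/4}(z_{k,i})$. Then $d_r\coloneqq(2N)^{-1}\sum_k2^{-k}\sum_id_{k,i}$ satisfies (i) with $c_0=1/(4N)$.

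(ii) Use (i) and Chebyshev's inequality, then sum over dyadic annuli, recalling that $q<p$.

(iii) Take $\eta(x)=\big(1-(c_0r)^{-1}\inf_{z\in B_r}d_r(x-z)\big)_+$.
\end{proof}

We call $\eta$ the \emph{cut-off function of $B_r$}. It satisfies $\cE(\eta)\le CV_rr^{-p}$ and $\cE_r(\eta f)\le C\cE_r(f)$. In particular, the functions $\vartheta_j$ are uniformly bounded. They are also upper semicontinuous, hence Borel. We also record that, by the definition of $\rho$,
\begin{equation}\label{gauge}
d\le\|d\|_{L^p(\nu)}\,\rho\qquad\text{for every gauge }d\in L^p(\nu).
\end{equation}

\subsection{The kernels $K_r$}

\begin{lemma}\label{lem.K}
We have $\beta_r\le K_r$, $\pi_r*K_r\le\varepsilon^{-1}K_r$, and $K_r(x+h)\le CK_r(x)$ whenever $\rho(h)<r$. If $\Psi\ge0$ satisfies $\pi_r*\Psi\le C_0\Psi$ and $\varepsilon\le1/(2C_0)$, then $K_r*\Psi\le CC_0\Psi$. For $\varepsilon_0$ small,
\begin{equation}\label{moment}
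K_r\le C/V_r,\qquad\int(r+\rho)^qK_r\,dx\le Cr^q .
\end{equation}
\end{lemma}

\begin{proof}
The first two inequalities are immediate. If $\rho(h)<r$, then $\beta_r(\cdot+h)\le V_r^{-1}\one_{B_{2r}(0)}\le C\beta_{3r}*\beta_r$. Hence $K_r(\cdot+h)\le C\pi_r*K_r\le CK_r$. The claim on $\Psi$ follows by summing a geometric series, because $\beta_r\,dx\le C\pi_r$. Finally, Lemma~\ref{lem.geo}(ii) bounds the mass of $\pi_r$ and gives
\begin{equation}\label{rhoq}
\pi_r*(r+\rho)^q\le C(r+\rho)^q .
\end{equation}
These two facts imply \eqref{moment}.
\end{proof}

\subsection{Two elementary lemmas}

\begin{lemma}\label{lem.alg}
If $A>B\ge0$ and $\eta_1,\eta_2\ge0$, then
\[
\eta_1^pA-\eta_2^pB\ge\tfrac12\eta_1^p(A-B)-C(p)\,|\eta_1-\eta_2|^p\,B\Big(\frac{A}{A-B}\Big)^q .
\]
\end{lemma}

\begin{proof}
By convexity, $\eta_2^p\le(1+t)\eta_1^p+Ct^{-q}|\eta_1-\eta_2|^p$ for $0<t\le1$. Take $t=(A-B)/(2A)$.
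\end{proof}

\begin{lemma}\label{lem.kato}
Let $0\le\varphi\in C_c^\infty(\R^n)$ and $\iint_{\supp\varphi\times\R^n}|\Delta u|^p\dm<\infty$. Then
\[
\langle\cL u_+,\varphi\rangle\le\liminf_{t\to0}\,\langle\cL u,\min\{\varphi,u_+/t\}\rangle .
\]
\end{lemma}

\begin{proof}
The integrands $\cJ(\Delta u)\Delta(\min\{\varphi,u_+/t\})$ are bounded below by the integrable function $-|\Delta u|^q|\Delta\varphi|$. They converge to $\cJ(\Delta u)\Delta(\varphi\one_{\{u>0\}})\ge\cJ(\Delta u_+)\Delta\varphi$. Apply Fatou's lemma.
\end{proof}

Applied to $k-u$, the lemma shows that the truncations $u\wedge k$ of a finite energy supersolution are supersolutions. Their Riesz measures converge to $\cL u$ by dominated convergence.

\section{Sobolev--Poincar\'e inequalities}\label{sec3}

\begin{lemma}\label{lem.sob}
There is $\kappa=\kappa(p,D)>1$ such that every $f\in W$ vanishing outside a ball $B_r$ satisfies
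\[
\fint_{B_r}|f|^{p\kappa}\,dx\le C\Big(\frac{r^p}{V_r}\,\cE(f)\Big)^\kappa .
\]
\end{lemma}

\begin{proof}
The map $h\mapsto\|f(\cdot+h)-f\|_p$ is a gauge, so \eqref{gauge} gives $\|f-\beta_t*f\|_p\le t\,\cE(f)^{1/p}$. If $S=\{f\ne0\}$, then $\|\beta_t*f\|_{L^p(S)}\le|S|V_t^{-1}\|f\|_p$. Let $N=\max\{\log_2D,2p\}$. By \eqref{D} and $V_{3t}\ge2V_t$, we have $V_t\ge2|S|$ for $t=Cr(|S|/V_r)^{1/N}$. Therefore
\[
\|f\|_p^p\le Cr^p(|S|/V_r)^{p/N}\cE(f).
\]
We may assume that $f$ is bounded. Put $E=r^pV_r^{-1}\cE(f)$ and $z_k=|\{|f|>2^k\}|/V_r$ for $k\in\Z$. The last inequality, applied to $(|f|-2^k)_+$, gives $2^{kp}z_{k+1}\le CEz_k^{p/N}$. With $\kappa_0=N/(N-p)$, the finite number $Z=\sup_k2^{kp\kappa_0}z_k$ thus satisfies $Z\le CEZ^{p/N}$. Hence $Z\le CE^{\kappa_0}$. Since also $z_k\le1$, the lemma holds with $\kappa=(1+\kappa_0)/2$.
\end{proof}

From now on we fix $\tau=\tau(p,D)>0$ so small that
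\begin{equation}\label{gamma}
\gamma\coloneqq q(1+\tau)\le(q-\tau)\kappa .
\end{equation}
In particular, $q<\gamma<q\kappa$.

\begin{lemma}\label{lem.poi}
With $N_0\coloneqq18/c_0$, every $f\in L^p_\loc(\R^n)$ satisfies
\[
\int_{B_r}\int_{B_r}|f(x)-f(y)|^p\,dx\,dy\le Cr^pV_r\iint_{B_{N_0r}\times B_{N_0r}}|\Delta f|^p\dm .
\]
\end{lemma}

\begin{proof}
Let $R=N_0r/3$, and let $E$ be any number larger than the double integral on the right. Put $\omega(h)=\|f(\cdot+h)-f\|_{L^p(B_{2R})}$ if $\rho(h)<R$, and $\omega(h)=0$ otherwise. Define
\[
d(h)\coloneqq\inf\Big\{\sum_{i=1}^k\big[E^{-1/p}(\omega(h_i)+\omega(-h_i))+d_R(h_i)\big]:k\ge1,\ h_1+\dots+h_k=h\Big\}.
\]
This function is even, subadditive and continuous at $0$, so it is a gauge. Taking $k=1$ shows that $\|d\|_{L^p(\nu)}\le3$, and so $d\le3\rho$ by \eqref{gauge}.

If $\rho(h)<2r$, there is thus a decomposition of $h$ whose total cost is less than $6r=c_0R$. By Lemma~\ref{lem.geo}(i), all the $h_i$ and all their partial sums belong to $B_R(0)$. Hence
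\[
\|f(\cdot+h)-f\|_{L^p(B_r)}\le\sum_i\omega(h_i)\le6rE^{1/p}.
\]
Raise this to the power $p$ and integrate over $h\in B_{2r}(0)$.
\end{proof}

\section{Fundamental estimates}\label{sec4}

Put $N_1\coloneqq9N_0$. In the next two subsections, $0\le v\in W^b_\loc(B_{N_1r})$ satisfies
\begin{equation}\label{super}
\cL v+r^{-p}v^q\ge\mu\ge0\qquad\text{in }B_{N_1r}
\end{equation}
in the sense of distributions. The zero order term will later absorb negative tails.

\subsection{Expansion of positivity}

\begin{lemma}\label{lem.pos}
If $k,\sigma>0$ and $|B_{4r}\cap\{v\ge k\}|\ge\sigma V_r$, then $\inf_{B_r}v\ge c\,k$, where $c$ depends also on $\sigma$.
\end{lemma}

\begin{proof}
\emph{Step 1: A logarithmic estimate.} Adding a small constant, we may assume that $\inf v>0$. Test \eqref{super} with $\eta^pv^{-q}$, where $\eta$ is the cut-off function of $B_{4N_0r}$. For a pair with $s=v(x)>t=v(y)$, apply Lemma~\ref{lem.alg} with $A=t^{-q}$ and $B=s^{-q}$. We have
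\[
(s-t)^q(A-B)\ge q\,|\log(s/t)|^p,\qquad (s-t)^qB\Big(\frac A{A-B}\Big)^q=\Big(\frac{1-t/s}{1-(t/s)^q}\Big)^q\le C .
\]
Hence $\iint_{B_{4N_0r}\times B_{4N_0r}}|\Delta\log v|^p\dm\le CV_rr^{-p}$. By Lemma~\ref{lem.poi}, for $0<\delta<1$,
\begin{equation}\label{small}
|B_{4r}\cap\{v<\delta k\}|\le C\sigma^{-1}|\log\delta|^{-p}\,V_r .
\end{equation}

\emph{Step 2: Iteration.} Let now $\eta$ be the cut-off function of $B_r$. For $i\ge0$ put
\[
t_i=1-2^{-i},\quad \eta_i=\min\{1,2^{i+1}(\eta-t_i)_+\},\quad k_i=\tfrac12(1+2^{-i})\delta k,\quad f_i=(k_i-v)_+,
\]
and $z_i=|\{\eta_if_i>0\}|/V_r$. Since $0\le f_i\le\delta k$, Lemma~\ref{lem.alg} gives
\[
-\cJ(\Delta v)\Delta(\eta_i^pf_i)\ge\cJ(\Delta f_i)\Delta(\eta_i^pf_i)\ge c\,|\Delta(\eta_if_i)|^p-C(\delta k)^p|\Delta\eta_i|^p .
\]
The last term is needed only when $\eta_if_i>0$ at one of the two points. Testing with $\eta_i^pf_i$ therefore yields $\cE(\eta_if_i)\le C2^{ip}(\delta k)^pr^{-p}V_rz_i$. On $\{\eta_{i+1}f_{i+1}>0\}$ we have $\eta_if_i\ge2^{-i-2}\delta k$. So Lemma~\ref{lem.sob} gives $z_{i+1}\le C4^{ip\kappa}z_i^\kappa$. By \eqref{small}, $z_0$ is as small as we wish if $\delta$ is small, and then $z_i\to0$. Thus $v\ge\delta k/2$ a.e.\ in $B_r$.
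\end{proof}

\subsection{A weak Harnack inequality with measure and tail}
A single obstacle problem gives all the information that we need on supersolutions.

\begin{proposition}\label{prop.wh}
Let $m=\inf_{B_r}v$. There is $w\in W$, with $w\ge0$ and $w=v$ on $B_r$, such that
\begin{equation}\label{wh1}
\cE_r(w\wedge k)\le Ck\,m^qV_rr^{-p}\qquad\text{for all }k>0 .
\end{equation}
Moreover,
\begin{equation}\label{wh2}
\Big(\fint_{B_r}v^\gamma\,dy\Big)^{q/\gamma}+\frac{r^p\mu(B_r)}{V_r}+r^p\fint_{B_r}\int_{\{\rho\ge5r\}}v(y+h)^q\,\nu(dh)\,dy\le Cm^q .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Balayage.} Let $\eta$ and $\zeta$ be the cut-off functions of $B_r$ and $B_{2r}$. Let $X$ be the space of functions in $W$ that vanish a.e.\ outside $B_{4r}$. Let $w$ minimize $\frac12\iint|\Delta w|^pa\dm+r^{-p}\|w\|_p^p$ among all $w\in X$ with $w\ge\eta v$ a.e.\ in $B_{2r}$. Then $w\ge0$. The functional
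\[
\ell(\varphi)\coloneqq\langle\cL w,\varphi\rangle+r^{-p}\int w^q\varphi\,dx,\qquad\varphi\in X,
\]
is nonnegative for $\varphi\ge0$, and it vanishes if $\varphi=0$ on $B_{2r}$.

Since $w\wedge v$ is a competitor, $\ell((w-v)_+)\le0$. Test \eqref{super} with $(w-v)_+$ and subtract. The monotonicity of $\cJ$ gives $\int(w^q-v^q)(w-v)_+\,dx\le0$. Thus $w\le v$, and $w=v$ on $B_r$.

Put $M=\ell(\zeta)$ and $A^q=r^pM/V_r$. If $\varphi\in X$ and $\varphi\le k$, then $(k\zeta-\varphi)_-$ vanishes on $B_{2r}$, and so $\ell(\varphi)\le kM$. Taking $\varphi=w\wedge k$ and using Lemma~\ref{lem.sob}, we get
\begin{equation}\label{levels}
\cE_r(w\wedge k)\le CkM,\qquad z(k)\coloneqq\frac{|\{w\ge k\}|}{V_r}\le C\min\{1,(A/k)^{q\kappa}\}.
\end{equation}

\emph{Step 2: Proof that $A\le Cm$.} We may assume that $M>0$. We have
\[
M\le C\iint|\Delta w|^q|\Delta\zeta|\dm+r^{-p}\int w^q\,dx .
\]
For $k=2^iA$, $i\in\Z$, consider the pairs with $k\le\max\{w(x),w(y)\}<2k$. There $\Delta w=\Delta(w\wedge2k)$. By H\"older's inequality and Lemma~\ref{lem.geo}(iii), these pairs contribute at most
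\[
C\,\cE_r(w\wedge2k)^{q/p}\big(z(k)V_rr^{-p}\big)^{1/p}\le CM\big(2^{iq}z(2^iA)\big)^{1/p}.
\]
The same bound holds for the part of the second integral where $k\le w<2k$. Therefore
\[
1\le C\sum_{i\in\Z}\big(2^{iq}z(2^iA)\big)^{1/p}.
\]
By \eqref{levels}, the terms with $|i|>i_0$ contribute at most $1/2$, for some $i_0=i_0(p,D,\Lambda)$. Hence $z(2^{-i_0}A)\ge c$. Since $w\le v\one_{B_{4r}}$, Lemma~\ref{lem.pos} gives $A\le Cm$. Now \eqref{levels} implies \eqref{wh1} and, because $\gamma<q\kappa$, the bound for the first term of \eqref{wh2}.

\emph{Step 3: The measure and the tail.} Let $\varphi\in C_c^\infty(B_r)$ with $0\le\varphi\le1$. Since $w=v$ on $B_r$, \eqref{super} gives
\[
M\ge\ell(\varphi)\ge\int\varphi\,d\mu+\int\varphi(y)\int\big[\cJ(v(y)-w(y+h))-\cJ(v(y)-v(y+h))\big]a(y,y+h)\,\nu(dh)\,dy .
\]
The bracket is nonnegative. If $\rho(h)\ge5r$, then $w(y+h)=0$ and the bracket is at least $2^{-q}v(y+h)^q-v(y)^q$. Let $\varphi\uparrow\one_{B_r}$, and use Lemma~\ref{lem.geo}(ii) together with the bound for $\fint_{B_r}v^q$ from Step 2.
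\end{proof}

\subsection{A decay estimate for upper level sets}

\begin{lemma}\label{lem.km}
Let $u\ge0$ be a solution to \eqref{eq} in $B_{3r}$. Let $l,\delta>0$ and $v=(u-l)_+/\delta$. Then
\[
\fint_{B_r}(v-1)_+^\gamma\,dx\le C\Big(\frac1{V_r}\int_{B_{3r}\cap\{v>0\}}(1+v)^\gamma\,dx+\frac1{V_r}\int_{B_{2r}\cap\{v>0\}}\nu_r*v^q\,dx+\frac{r^p\mu(B_{3r})}{\delta^qV_r}\Big)^\kappa .
\]
\end{lemma}

\begin{proof}
Suppose first that $u$ is bounded. Let $\eta$ be the cut-off function of $B_r$, and put
\[
T(t)=1-(1+t)^{-\tau},\qquad G(t)=\int_0^t(T')^{1/p}.
\]
Since $\eta^pT(v)\le\eta$, we have $\langle\cL u,\eta^pT(v)\rangle\le\int\eta\,d\mu$. Consider a pair with $u(x)\ge u(y)$, and write $s=v(x)\ge t=v(y)$. Then
\[
\delta^{-q}\cJ(\Delta u)\Delta(\eta^pT(v))\ge I\coloneqq(s-t)^q\big(\eta(x)^pT(s)-\eta(y)^pT(t)\big).
\]
If $\rho(x-y)\ge r$, we use $I\ge-s^q\eta(y)^p\one_{\{t>0\}}$. If $\rho(x-y)<r$, we use Lemma~\ref{lem.alg} together with
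\[
(s-t)^q(T(s)-T(t))\ge(G(s)-G(t))^p,\quad\Big(\frac{s-t}{T(s)-T(t)}\Big)^q\le C(1+s)^\gamma,\quad G(t)^p\le C(1+s)^\gamma .
\]
This gives
\[
I\ge c\,|\Delta(\eta G(v))|^p-C|\Delta\eta|^p(1+s)^\gamma\one_{\{s>0\}}\one_{B_{3r}}(x).
\]
The pairs with $\rho(x-y)\ge r$ contribute at most $Cr^{-p}\|\eta G(v)\|_p^p$ to $\cE(\eta G(v))$. Integrating, we find that $r^pV_r^{-1}\cE(\eta G(v))$ is at most $C$ times the sum in parentheses, with $\int\eta\,d\mu$ in place of $\mu(B_{3r})$. By \eqref{gamma}, $G(t)^{p\kappa}\ge c(t-1)_+^\gamma$, so Lemma~\ref{lem.sob} gives the claim.

For general $u$, apply this to $u\wedge k$. The measure term converges by vague convergence, and the other terms by monotone convergence.
\end{proof}

\section{Potential estimates}\label{sec5}

\subsection{The lower bound}
For a bounded measurable $u\ge0$ on $\R^n$ define
\[
m_j(x)\coloneqq\inf_{B_{r_j}(x)}u,\qquad e_j(x)\coloneqq\sup_{i\le j}\,2^{-(j-i)/2}\big(m_j(x)-m_i(x)\big).
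\]
These are Borel functions, $m_j\uparrow u_*$, and $e_j\le m_j$. Since $e_j\le\sum_{l<j}2^{-(j-l)/2}(m_{l+1}-m_l)$, we have
\begin{equation}\label{sum}
\sum_{j\in\Z}e_j(x)\le C\,u_*(x).
\end{equation}
The key fact is that $e_j^q$ satisfies a linear inequality. Put $N_2\coloneqq6N_1$.

\begin{lemma}\label{lem.env}
Let $u\ge0$ be a bounded supersolution in $B_{N_2r_j}(x)$, with Riesz measure $\mu$. Then
\begin{align}
r_j^p\,\beta_j*\mu(x)&\le Ce_j(x)^q,\label{e1}\\
\int\big(m_j(x+h)-m_j(x)\big)_+^q\,\pi_j(dh)&\le Ce_j(x)^q,\label{e2}\\
\pi_j*e_j^q(x)&\le Ce_j(x)^q.\label{e3}
\end{align}
Moreover, there is $w\in W$, with $w\ge0$ and $w\ge u-m_j(x)$ on $B_{6r_j}(x)$, such that
\begin{equation}\label{e4}
\cE_{r_j}(w\wedge k)\le Ck\,e_j(x)^qV_{r_j}r_j^{-p}\qquad\text{for all }k>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $r=6r_j$ and $i=j-i_0$, where $i_0$ is a large constant; in particular $r_i\ge2N_1r$. Put
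\[
v\coloneqq(u-m_i(x))_++C_1e_j(x).
\]
In $B_{N_1r}(x)$ we have $\cL v=\mu-f$, where
\[
f(y)=\int\big[\cJ(s+z)-\cJ(s)\big]a(y,y+h)\,\nu(dh),\qquad s=u(y)-m_i(x)\ge0,\quad z=(m_i(x)-u(y+h))_+ .
\]
If $\rho(h)<r_l/2$ with $l\le i$, then $y+h\in B_{r_l}(x)$, and so $z\le m_i(x)-m_l(x)$ for a.e.\ $y$. Hence $z=0$ when $\rho(h)<r_i/2$, and $z\le C(\rho(h)/r_j)^{1/2}e_j(x)$ otherwise. By Lemma~\ref{lem.geo}(ii),
\[
f(y)\le Cr_i^{-p}s^q+Cr^{-p}e_j(x)^q\le r^{-p}v(y)^q
\]
if $i_0$ and $C_1$ are large. Thus $v$ satisfies \eqref{super} for the radius $6r_j$, and therefore also for the radius $r_j$. In both cases its infimum over the ball is at most $Ce_j(x)$.

Proposition~\ref{prop.wh} with radius $6r_j$ gives \eqref{e1}, \eqref{e4} and
\begin{equation}\label{leb}
\fint_{B_{6r_j}(x)}(u-m_i(x))^\gamma\,dy\le Ce_j(x)^\gamma .
\end{equation}
So $m_j(x+h)-m_j(x)\le Ce_j(x)$ when $\rho(h)<5r_j$. For the remaining $h$, note that
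\[
\big(m_j(x+h)-m_j(x)\big)_+^q\le\fint_{B_{r_j}(x)}v(y+h)^q\,dy,
\]
and use \eqref{wh2} with radius $r_j$. This proves \eqref{e2}.

Given $h$, let $l$ be the largest integer with $l\le j$ and $\rho(h)\le r_l$. For every $k\le j$ we have $m_k(x+h)\ge m_{\min\{k,l\}-1}(x)$. Hence
\[
2^{-(j-k)/2}\big(m_j(x+h)-m_k(x+h)\big)\le\big(m_j(x+h)-m_j(x)\big)_++2^{(j-l+1)/2}e_j(x).
\]
Taking the supremum over $k$ gives
\[
e_j(x+h)\le\big(m_j(x+h)-m_j(x)\big)_++C\big(1+\rho(h)/r_j\big)^{1/2}e_j(x).
\]
Now \eqref{e3} follows from \eqref{e2} and Lemma~\ref{lem.geo}(ii).
\end{proof}

\begin{remark}\label{rmk.leb}
By \eqref{sum} and \eqref{leb}, the averages of a bounded supersolution over $B_{6r_j}(x)$ converge to $u_*(x)$ at every $x\in\Omega$. So $u=u_*$ a.e.\ in $\Omega$, by Lebesgue's theorem in doubling spaces. The same follows for solutions to \eqref{eq}, since $(u\wedge k)_*=u_*\wedge k$.
\end{remark}

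\begin{proof}[Proof of Theorem~\ref{thm.loc}(ii)]
Let $u$ be bounded. By Lemma~\ref{lem.env}, $r_j^p\chi_j(\beta_j*\mu)\le Ce_j^q$ and $P_je_j^q\le C_0e_j^q$ everywhere, with $C_0=C_0(p,D,\Lambda)$. If $\varepsilon_0\le1/(2C_0)$, the $j$-th term of the series is at most $Ce_j(x)$, and \eqref{sum} concludes the proof. For general $u$, apply this to $u\wedge k$. Then use Fatou's lemma and the lower semicontinuity of the measure of open balls under vague convergence.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm.loc}(i)]
We may assume that the right-hand side is finite at the point under consideration. Below, $x$ denotes a variable point.

\emph{Step 1: Construction of the levels.} Fix $t>0$, and for $j\ge j_0$ put
\[
b_j\coloneqq\big(K_j*(r_j^p\mu+u^q\one_{S_j})+tr_j\big)^{1/q}.
\]
By Lemma~\ref{lem.K},
\begin{equation}\label{adm}
b_j(x+h)\le Cb_j(x)\ \text{ if }\rho(h)<r_j,\qquad\nu_j*b_j^q\le Cb_j^q .
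\end{equation}
In particular, $b_j$ is finite everywhere. Define
\[
\hat b_j(x)\coloneqq\sup_yb_j(y)\Big(1-\frac{\rho(x-y)}{r_j}\Big)_+,\qquad c_j\coloneqq\sum_{i=j_0}^j2^{-(j-i)/2}\hat b_i,\qquad U_j\coloneqq\sum_{i=j_0}^jc_i .
\]
Then $b_j\le\hat b_j\le Cb_j$, $c_j\le\sqrt2\,c_{j+1}$, and $U_j\le C\sum_{i\ge j_0}b_i$. Moreover $|\hat b_i(x+h)-\hat b_i(x)|\le C\rho(h)r_i^{-1}b_i(x)$ if $\rho(h)<r_i$. Splitting at $\rho(h)=r_i$ and using \eqref{adm} and Lemma~\ref{lem.geo}(ii), we get
\[
\int|\hat b_i(x+h)-\hat b_i(x)|^q\,\nu_j(dh)\le C(r_j/r_i)^qb_i(x)^q\qquad\text{for }j_0\le i\le j .
\]
The function $\omega_j(x,h)\coloneqq|c_j(x+h)-c_j(x)|+|U_j(x+h)-U_j(x)|$ is at most $C\sum_{i\le j}|\hat b_i(x+h)-\hat b_i(x)|$. Also $(r_j/r_i)b_i\le2^{-(j-i)/2}c_j$. Summing geometric series gives
\begin{equation}\label{osc}
\omega_j(x,h)\le C\frac{\rho(h)}{r_j}c_j(x)\ \text{ if }\rho(h)<r_j,\qquad\int\omega_j(x,h)^q\,\nu_r(dh)\le Cc_j(x)^q\ \text{ if }r\le r_j .
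\end{equation}
In the second estimate we used the first one on $\{r\le\rho<r_j\}$, and $\nu_r\le\nu_j$ on $\{\rho\ge r_j\}$.

Fix a constant $\theta\le1/(4N_1+8)$ so small that, with $s_j\coloneqq\theta r_j$,
\begin{equation}\label{theta}
|U_j(y)-U_j(x)|\le\tfrac18c_{j+1}(x),\qquad c_{j+1}(y)\ge\tfrac12c_{j+1}(x)\qquad\text{for }y\in B_{2s_j}(x).
\end{equation}

\emph{Step 2: The iterated quantity.} Let $H\ge1$ be chosen later. Put $\Omega_{j_0}\coloneqq\emptyset$, and $\Omega_j\coloneqq\{x:B_{r_j/2}(x)\subset\Omega\}$ for $j>j_0$. Define
\[
F_j\coloneqq\frac{(u-HU_j)_+}{Hc_j},\qquad Y_j\coloneqq\sup_{x\in\Omega_j}\fint_{B_{s_j}(x)}F_j^\gamma\,dy,\qquad Z_j\coloneqq Y_j+H^{-q},
\]
with $Y_{j_0}=0$. We claim that
\begin{equation}\label{F}
\fint_{B_{s_j}(z)}(F_j-1)_+^q\,dy\le CZ_j\ \text{ for all }z,\qquad\fint_{B_{s_j}(z)}F_j^\gamma\,dy\le CZ_j\ \text{ if }B_{N_1s_j}(z)\subset\Omega .
\end{equation}
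This is clear for $z\in\Omega_j$, since $(F_j-1)_+^q\le F_j^\gamma$. If $z\notin\Omega_j$, then $B_{r_j/2}(z)\subset S_j$, and so $\fint_{B_{s_j}(z)}u^q\,dy\le Cb_j(z)^q$. On this ball $F_j\le Cu/(Hb_j(z))$, which gives the first bound. The second bound follows in the same way, because \eqref{wh2}, applied to the truncations of $u$, bounds the $L^\gamma$-average of $u$ by its $L^q$-average.

\emph{Step 3: The recursive inequality.} Let $x\in\Omega_{j+1}$ and $r=s_{j+1}=s_j/2$. We apply Lemma~\ref{lem.km} on $B_r(x)$ with
\[
\delta=\tfrac18Hc_{j+1}(x),\qquad l=HU_j(x)+2\delta,\qquad v=(u-l)_+/\delta .
\]
By \eqref{theta}, $HU_j\le l-\delta$ on $B_{3r}(x)$. So $1+v\le Hc_jF_j/\delta\le CF_j$ on $B_{3r}(x)\cap\{v>0\}$. Cover $B_{3r}(x)$ by boundedly many balls $B_{s_j}(z)$ with $z\in B_{3r}(x)$. By the choice of $\theta$, the second part of \eqref{F} applies to them. Hence
\begin{equation}\label{local}
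|B_{3r}(x)\cap\{v>0\}|\le\int_{B_{3r}(x)\cap\{v>0\}}(1+v)^\gamma\,dy\le CZ_jV_r .
\end{equation}

Next we estimate the tail. For $y\in B_{2r}(x)=B_{s_j}(x)$ and any $h$,
\[
v(y+h)\le\frac{(u(y+h)-HU_j(y))_+}{\delta}\le\frac{C}{c_j(x)}\Big[c_j(y)+\omega_j(y,h)+c_j(x+h)\big(F_j(y+h)-1\big)_+\Big].
\]
Here we used $c_j(y+h)\le Cc_j(x+h)$, which follows from \eqref{osc}. By \eqref{osc} again, the first two terms contribute at most $C$ to $\nu_r*v^q(y)$. By \eqref{local}, their integral over $B_{2r}(x)\cap\{v>0\}$ is at most $CZ_jV_r$. In the third term we integrate first in $y$, using the first part of \eqref{F} with $z=x+h$. We then integrate in $h$, using $\nu_r*c_j^q\le Cc_j^q$, which is a consequence of \eqref{osc}. Altogether,
\[
\int_{B_{2r}(x)\cap\{v>0\}}\nu_r*v^q\,dy\le CZ_jV_r .
\]
Finally, $r^p\mu(B_{3r}(x))/V_r\le Cb_j(x)^q\le CH^{-q}\delta^q$. Lemma~\ref{lem.km} now gives $\fint_{B_r(x)}(v-1)_+^\gamma\,dy\le CZ_j^\kappa$.

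By \eqref{theta}, on $B_r(x)$ we have $Hc_{j+1}\ge4\delta$ and $HU_{j+1}\ge l+\delta$. Thus $F_{j+1}\le(v-1)_+$ there, and
\[
Y_{j+1}\le C_2\,(Y_j+H^{-q})^\kappa
\]
with $C_2$ independent of $H$.

\emph{Step 4: Conclusion.} Choose $H$ so large that $C_2(2H^{-q})^\kappa\le H^{-q}$. By induction, $Y_j\le H^{-q}\le1$ for all $j$. Any $x\in\Omega$ lies in $\Omega_j$ for large $j$, and then $F_j\le1$ on a subset of $B_{s_j}(x)$ of positive measure. Therefore
\[
\inf_{B_{s_j}(x)}u\le H\sup_{B_{s_j}(x)}(U_j+c_j)\le CU_j(x)\le C\sum_{i\ge j_0}b_i(x).
\]
Let $j\to\infty$, and then $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
The second inequality is Theorem~\ref{thm.loc}(ii) with $\Omega=\R^n$. For the first one, note that $S_j=\emptyset$ for $j>j_0$. By Theorem~\ref{thm.loc}(i), it suffices to show that $K_{j_0}*u^q\le Cm_{j_0}^q$. By monotone convergence we may assume that $u$ is a bounded supersolution. Then $\beta_{j_0}*u^q\le Cm_{j_0}^q$ by \eqref{wh2}, and $\pi_{j_0}*m_{j_0}^q\le C_0m_{j_0}^q$ by \eqref{e2}. For $\varepsilon_0\le1/(2C_0)$ we can sum the series \eqref{defK}. The last assertion follows by applying the result to $u-\inf u$ and letting $j_0\to-\infty$.
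\end{proof}

\section{The Wiener criterion}\label{sec6}

The solution $u_g$ is obtained by minimizing $\iint|\Delta u|^pa\dm$ over $g+W_0(\Omega)$. The functional is coercive there by Lemma~\ref{lem.sob}, and truncation gives $|u_g|\le\sup|g|$. Write $E\coloneqq\R^n\setminus\Omega$.

\subsection{Sufficiency}
Suppose that $x_0$ is not regular. We show that the series in \eqref{wiener} converges. Changing the sign of $g$ if necessary, there are $u=u_g$ and $k$ with
\[
\operatorname*{ess\,limsup}_{x\to x_0}u>k>g(x_0).
\]
Choose $B=B_R(x_0)$ such that $g<k$ on $B$, and put $f=(u-k)_+$. Approximate $u$ by $g+\varphi_i$ with $\varphi_i\in C_c^\infty(\Omega)$. This shows that $\zeta f\in W_0(\Omega)$ for cut-off functions $\zeta$ supported in $B$. It also shows that $\min\{\varphi,f/t\}\in W_0(\Omega)$ for $0\le\varphi\in C_c^\infty(B)$ and $t>0$. So $\cL f\le0$ in $B$, by Lemma~\ref{lem.kato}.

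With $M=\|f\|_\infty$, the function $v=M-f\ge0$ is a bounded supersolution in $B$, and $\delta\coloneqq M-v_*(x_0)>0$. Let $m_j$ and $e_j$ refer to $v$, and let $j$ be so large that $N_2r_j\le R/2$. We claim that
\begin{equation}\label{mazya}
(M-m_j(y))^q\,\vartheta_j(y)\le Ce_j(y)^q\qquad\text{for }y\in B_{R/2}(x_0).
\end{equation}
We may assume that $k'\coloneqq M-m_j(y)>0$. Take $w$ from Lemma~\ref{lem.env} at the point $y$, and let $\zeta$ be the cut-off function of $B_{2r_j}(y)$. Then $w\wedge k'+\zeta f\ge k'$ on $B_{2r_j}(y)$. Choose $\psi_i\in C_c^\infty(\Omega)$ converging to $\zeta f$ in $W$. The functions $(w\wedge k'+\zeta f-\psi_i)/k'$ are competitors for $\capa_{r_j}(E\cap\overline B_{r_j}(y))$, and they converge to $(w\wedge k')/k'$. Hence \eqref{mazya} follows from \eqref{e4}.

Now consider
\[
\Psi(y)\coloneqq e_j(y)^q+\big(m_j(y)-m_j(x_0)\big)_+^q+(M/R)^q\big(r_j+\rho(y-x_0)\big)^q .
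\]
We claim that, on all of $\R^n$,
\[
\delta^q\vartheta_j\le C\Psi,\qquad\pi_j*\Psi\le C_0\Psi,\qquad C_0=C_0(p,D,\Lambda).
\]
On $B_{R/2}(x_0)$, the first inequality follows from \eqref{mazya}, from $\vartheta_j\le C$, and from $\delta\le M-m_j(y)+(m_j(y)-m_j(x_0))_+$. The second follows there from \eqref{e2}, \eqref{e3} and \eqref{rhoq}. Outside this ball $\Psi\ge2^{-q}M^q$, and both inequalities follow from $e_j,m_j,\delta\le M$ and \eqref{rhoq}.

For $\varepsilon_0\le1/(2C_0)$, Lemma~\ref{lem.K} gives
\[
\delta\,\big(K_j*\vartheta_j(x_0)\big)^{1/q}\le C\Psi(x_0)^{1/q}\le C\big(e_j(x_0)+Mr_j/R\big).
\]
The right-hand side is summable by \eqref{sum}.

\subsection{Necessity}
Let $R=r_{j_0}$, $B^*=B_{10R}(x_0)$, and let $F\subset E\cap\overline B_R(x_0)$ be compact. Consider the functions in $W$ that vanish outside $B^*$ and are at least $1$ a.e.\ near $F$. Let $v_F$ minimize $\iint|\Delta v|^pa\dm$ over the closure of this convex set. Then $0\le v_F\le1$, and $v_F$ is a bounded supersolution in $B^*$ whose Riesz measure $\mu$ is carried by $F$. Multiplying competitors by a cut-off function shows that $\cE(v_F)\le C\capa_R(F)$. Define $\vartheta_j^F\le\vartheta_j$ by replacing $E$ with $F$.

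\begin{lemma}\label{lem.cap}
There is a function $\omega$, independent of $j_0$ and $F$, with $\omega(t)\to0$ as $t\to0$, such that
\[
(v_F)_*(x_0)\le C\sum_{j\ge j_0}\big(K_j*\vartheta_j^F(x_0)\big)^{1/q}+\omega\big(R^p\capa_R(F)/V_R\big).
\]
\end{lemma}

\begin{proof}
Write $v=v_F$. Let $j\ge j_0$, and suppose that $F'=F\cap\overline B_{r_j}(y)$ is nonempty. Take a competitor $f$ for $\capa_{r_j}(F')$ with $0\le f\le1$. Let $\varphi$ be its product with the cut-off function of $B_{2r_j}(y)$. Then $\varphi$ has compact support in $B^*$ and equals $1$ near $F'$. By the positivity of $\cL v$ and Lemma~\ref{lem.alg}, applied to the values of $2-v$,
\[
\mu(F')\le\langle\cL v,(2-v)\varphi^p\rangle\le C\cE(\varphi)\le C\cE_{r_j}(f).
\]
Thus $r_j^p\beta_j*\mu\le C\vartheta_j^F$ everywhere. Lemma~\ref{lem.K} implies $K_j\le CK_j*\beta_j$, so $r_j^pK_j*\mu\le CK_j*\vartheta_j^F$.

Apply Theorem~\ref{thm.loc}(i) in $B^*$. It remains to estimate the terms $K_j*(v^q\one_{S_j})(x_0)$. For $j>j_0$ the set $S_j$ does not meet $B_{9R}(x_0)$. So by \eqref{moment} each term is at most $C2^{-(j-j_0)q}$. By \eqref{moment} and Lemma~\ref{lem.sob}, it is also at most $CD^{j-j_0}t^{q/p}$, where $t=R^p\capa_R(F)/V_R$. We may take $\omega(t)=C\sum_{l\ge0}\min\{2^{-l},D^{l/q}t^{1/p}\}$.
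\end{proof}

Assume that the series in \eqref{wiener} converges. We first show that $\capa_1(\{x_0\})=0$. Otherwise, translation invariance and mollification show that $W$ embeds into the bounded continuous functions. For $F=\{x_0\}$ we then have $(v_F)_*(x_0)=1$, for every $j_0$. On the other hand,
\[
R^p\capa_R(F)/V_R\le K_{j_0}*\vartheta^F_{j_0}(x_0).
\]
So the bound in Lemma~\ref{lem.cap} tends to $0$ as $j_0\to\infty$, a contradiction.

Now fix $j_0$ with $\Omega\subset B_R(x_0)$, and let $F=E\cap\overline B_t(x_0)$. As $t\to0$, we have $\capa_r(F)\to0$ for every $r$, and so $\sup\vartheta_j^F\to0$ for every $j$. By Lemma~\ref{lem.cap} and dominated convergence, $(v_F)_*(x_0)<1$ for some small $t$.

Choose $g\in C_c^\infty(B_t(x_0))$ with $0\le g\le1$ and $g(x_0)=1$. Approximate $u_g$ by $g+\varphi_i$ with $\varphi_i\in C_c^\infty(\Omega)$, and $v_F$ by functions $f_i$ that are at least $1$ near $F$. Each $(g+\varphi_i-(f_i)_+)_+$ has compact support in $\Omega$. Hence $\varphi\coloneqq(u_g-v_F)_+\in W_0(\Omega)$, and $\langle\cL u_g-\cL v_F,\varphi\rangle\le0$. The strict monotonicity of $\cJ$ gives $\cE(\varphi)=0$, so $u_g\le v_F$. Therefore
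\[
\operatorname*{ess\,liminf}_{x\to x_0}u_g<1=g(x_0),
\]
and $x_0$ is not regular. This completes the proof of Theorem~\ref{thm.wiener}. \qed

\section{Examples}\label{sec7}

In this section, constants and the required smallness of $\varepsilon$ may depend on the parameters of the example.

\subsection{Kernels of general order}
As in \cite{OS}, let $\phi>0$ on $(0,\infty)$ satisfy $\Phi(1)<\infty$ and, for some $s\in(0,1)$ and $L\ge1$,
\[
\phi(\lambda t)\le L\lambda^{(1-s)p}\phi(t)\qquad\text{for }\lambda\ge1,\ t>0 .
\]
Then $\Phi$ satisfies the same inequality, and $\phi\le Lp\,\Phi$. Let $\sigma$ be a symmetric probability measure on the unit sphere that is not carried by a hyperplane. Put
\[
\nu(A)=\int\int_0^\infty\one_A(t\xi)\,\frac{\phi(t)}{t^{1+p}}\,dt\,\sigma(d\xi).
\]

\begin{proposition}\label{prop.rho}
We have $\rho(h)\asymp|h|\,\Phi(|h|)^{-1/p}$, and \eqref{D} holds. The constants depend only on $n,p,L,\sigma$ and a positive lower bound for $s$.
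\end{proposition}

\begin{proof}
The gauge $d=\min\{|\cdot|,t\}$ satisfies $\int d^p\,d\nu\le C\Phi(t)$. This gives the lower bound.

For the upper bound, first let $d$ be a gauge on $\R$ and $0<r\le t$. Write $t=k\alpha$ with an integer $k\le5t/r$ and $\alpha\le r/4$. Average $d(\alpha)\le d(b)+d(b+\alpha)$ over $b\in[r/2,3r/4]$. This gives
\[
\Big(\frac{d(t)}t\Big)^p\le\frac Cr\int_{r/2}^r\Big(\frac{d(b)}b\Big)^p\,db .
\]
Multiplying by $\phi(r)/r$ and integrating over $r\in(0,t)$, we obtain
\[
\Phi(t)\,t^{-p}d(t)^p\le C\int_0^td(b)^p\phi(b)\,b^{-1-p}\,db .
\]
Now let $d$ be a gauge on $\R^n$ with $\int d^p\,d\nu\le1$. There are $n$ sets of positive $\sigma$-measure such that any choice of one vector from each has determinant at least $c$ in absolute value. In each set choose $\xi_i$ with $\int_0^\infty d(b\xi_i)^p\phi(b)b^{-1-p}\,db\le C$. Write $h=\sum t_i\xi_i$ with $|t_i|\le C|h|$, and use subadditivity.

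Finally, $r(t)=t\Phi(t)^{-1/p}$ satisfies $c\lambda^s\le r(\lambda t)/r(t)\le\lambda$ for $\lambda\ge1$. This gives both the upper bound and \eqref{D}.
\end{proof}

\begin{proposition}\label{prop.classical}
Assume \eqref{D} and $\nu(dh)\le C\rho(h)^{-p}V_{\rho(h)}^{-1}\,dh$. Then $\bW\mu\asymp\sum_{j\in\Z}(r_j^p\beta_j*\mu)^{1/q}$, and \eqref{wiener} is equivalent to $\sum_{j\ge0}\vartheta_j(x_0)^{1/q}=\infty$.
\end{proposition}

\begin{proof}
Let $H_r=\sum_{k\ge0}2^{-kp}\beta_{2^kr}$. Then $\pi_r\le CH_r\,dx$. Also $H_r*H_r\le CH_r$, because $\beta_R*\beta_{R'}\le C\beta_{2R}$ for $R'\le R$. So $\beta_r\le K_r\le CH_r$ for small $\varepsilon$, and the first claim follows by summing geometric series.

Let $R=r_{j-k}$ with $k\ge0$, and let $f$ be a competitor for the capacity of $E\cap\overline B_{2R}(x_0)$. For $y\in B_R(x_0)$, let $\zeta_y$ be the cut-off function of $B_{2r_j}(y)$, chosen as the translate of a fixed one. Then $\zeta_yf$ is a competitor for $E\cap\overline B_{r_j}(y)$. By Fubini's theorem,
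\[
\int\cE_{r_j}(\zeta_yf)\,dy\le CV_{r_j}\cE_{r_j}(f)\le CV_{r_j}2^{kp}\cE_{2R}(f).
\]
Hence $\beta_R*\vartheta_j(x_0)\le C\vartheta_{j-k-1}(x_0)$. Together with the monotonicity of capacity, this gives
\[
c\,\vartheta_{j+1}(x_0)\le K_j*\vartheta_j(x_0)\le C\sum_{k\ge0}2^{-kp}\vartheta_{j-k-1}(x_0).
\]
Since the $\vartheta_i$ are uniformly bounded, the second claim follows.
\end{proof}

For uniform $\sigma$, the hypothesis of Proposition~\ref{prop.classical} follows from Proposition~\ref{prop.rho} and $\phi\le Lp\,\Phi$. This proves \eqref{WOS} and the classical Wiener test for the equations of \cite{OS}.

\subsection{Orthotropic kernels}
Let $\nu$ be given by \eqref{axes}. Proposition~\ref{prop.rho} on each axis gives $\rho(h)\asymp\max_i|h_i|^{s_i}$, so \eqref{D} holds. Moreover,
\begin{equation}\label{Kaxes}
K_r(x)\asymp\prod_{i=1}^nr^{-1/s_i}\big(1+r^{-1/s_i}|x_i|\big)^{-1-s_ip}.
\end{equation}
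By anisotropic scaling it suffices to take $r=1$. Call the right-hand side $H$. The one-dimensional functions $(1+|t|)^{-1-s_ip}$ dominate their own convolution squares up to a constant, so $\pi_1*H\le CH$. Hence $K_1\le CH$ for small $\varepsilon$. Conversely, high convolution powers of $\beta_1$ are bounded below on any given bounded set. Combining such a power with one long jump along each axis for which $|x_i|$ is large gives $K_1\ge cH$. For $s_i\equiv s$, \eqref{Kaxes} yields \eqref{Waxes}.

\begin{proposition}
Let $s_i\equiv s$ and $n>2sp+1$. There are a bounded open set $\Omega$ and a point $0\in\partial\Omega$ with $\sum_{j\ge0}\vartheta_j(0)^{1/q}<\infty$ that is regular for \eqref{axes}, for every coefficient $a$. The same point is irregular for the fractional $p$-Laplacian of order $s$.
\end{proposition}

\begin{proof}
For $k\ge1$ put $\alpha_k=\frac14k^{-q/(1+sp)}$ and $t_k=\alpha_k2^{-k}$. Let $E_k=\{|x-2^{-k}\mathbf e_1|\le t_k\}$ and
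\[
\Omega=\{0<|x|<1\}\setminus\bigcup_kE_k .
\]
For both operators, a Euclidean ball of radius $t\le Cr^{1/s}$ has $\capa_r$ at most $Ct^{n-sp}$. By subadditivity, $\vartheta_j(0)\le C\alpha_k^{n-sp}$ when $r_j^{1/s}\asymp2^{-k}$ and $k$ is large. Since $n-sp>1+sp$, the classical series converges for both operators. By Proposition~\ref{prop.classical} and Theorem~\ref{thm.wiener}, the origin is irregular for the fractional $p$-Laplacian.

For \eqref{axes}, choose $j=j(k)$ with $r_j^{1/s}\asymp t_k$; each $j$ is used boundedly many times. On $E_k$ we have $\vartheta_j\ge c$, by the $L^p$ term in the capacity. There also $K_j\ge ct_k^{-n}\alpha_k^{1+sp}$, by \eqref{Kaxes}. Thus $(K_j*\vartheta_j(0))^{1/q}\ge c/k$, and \eqref{wiener} holds.
\end{proof}

\end{document}
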